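\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\DeclareMathOperator{\js}{js}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}

\title{Tight bounds for judicious partitions of hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
When the vertices of a $k$-uniform hypergraph with $m$ edges are split into $r$ parts at random, each part spans $m/r^k$ edges on average. We prove that for $k\geq 4$, $r\geq 2$ and large $m$, all parts can be kept below this average at once, and we determine by how much: there is a partition in which every part spans at most $m/r^k-\Omega(m^{2/3})$ edges, and this is best possible. The result is a sharp common strengthening of two conjectures. Bollob\'as and Scott conjectured in 1997 that $m/r^k+o(m)$ can be achieved in every part. Conlon, Fox, Kwan and Sudakov conjectured that, for two parts, $\Omega(m^{2/3})$ edges can be saved in total, and Janzer and Portier recently proved this with exponent $2/3-\eps$ for large $k$.
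\end{abstract}

\maketitle

\section{Introduction}

A \emph{cut} of a hypergraph $H$ splits its vertex set in two, and its \emph{size} is the number of edges meeting both sides. If $H$ is $k$-uniform with $m$ edges, a random cut has expected size $(1-2^{1-k})m$. The amount by which the largest cut exceeds this is the \emph{surplus} of $H$. Edwards \cite{Ed} proved that graphs have surplus $\Omega(\sqrt m)$, which is tight for complete graphs. Conlon, Fox, Kwan and Sudakov \cite{CFKS} showed that $\sqrt m$ is also the right order for $k=3$, where Steiner triple systems are extremal, but that the surplus is $\Omega(m^{5/9})$ for $k\geq4$. They made a conjecture about cuts with any number of parts, whose two-part case is the following.

\begin{conjecture}[Conlon--Fox--Kwan--Sudakov \cite{CFKS}]\label{conj:CFKS}
For $k\geq4$, every $k$-uniform hypergraph with $m$ edges has surplus $\Omega(m^{2/3})$.
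\end{conjecture}

R\"aty and Tomon \cite{RT} used spectral methods to make progress on cuts with $k-1$ or $k$ parts. Janzer and Portier then came close to the conjectured exponent when the uniformity is large. For two parts, their result reads as follows.

\begin{theorem}[Janzer--Portier \cite{JP}]\label{thm:JP}
If $\eps>0$ and $k>k_0(\eps)$, then every $k$-uniform hypergraph with $m$ edges has surplus $\Omega(m^{2/3-\eps})$.
\end{theorem}

A large cut controls the total number of edges inside the two parts, but almost all of these edges may lie in the same part. In a \emph{judicious} partition, every part is required to span few edges; see the survey of Scott \cite{Sc}. Bollob\'as and Scott \cite{BS99} proved that every graph has a partition into $r$ parts, each spanning at most $m/r^2+O(\sqrt m)$ edges. Complete graphs show that a positive error term of this order is needed. For hypergraphs, even the leading term has been a long-standing problem.

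\begin{conjecture}[Bollob\'as--Scott \cite{BS97}]\label{conj:BS}
For fixed $k\geq3$ and $r\geq2$, every $k$-uniform hypergraph with $m$ edges has a partition into $r$ parts, each spanning at most $m/r^k+o(m)$ edges.
\end{conjecture}

Bollob\'as and Scott \cite{BS97} proved the case $k=3$ with error term $O(m^{6/7})$, which Lin and Zeng \cite{LZ1} recently reduced to $O(m^{2/3})$. Hou, Wu, Zeng and Zhu \cite{HWZZ} proved the case $k=4$ with error term $O(m^{8/9})$. The general case is recorded as open in \cite{LZ2}, even for $r=2$.

We determine the order of the second term for every $k\geq4$. In contrast with graphs, it is negative.

\begin{theorem}\label{thm:main}
For every $k\geq4$ there are $c,C>0$ such that, for every $r\geq2$, every $k$-uniform hypergraph with $m\geq Cr^k$ edges has a partition into $r$ parts, each spanning at most
\[
\frac{m}{r^k}-c\Big(\frac{m}{r^k}\Big)^{2/3}
\]
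edges.
\end{theorem}

Theorem \ref{thm:main} implies Conjecture \ref{conj:CFKS}, with the surplus shared between the two sides, and all remaining cases of Conjecture \ref{conj:BS}. The examples above show that it fails for $k\leq3$. It is tight for every fixed $k$ and $r$.

\begin{proposition}\label{prop:tight}
Fix $k\geq4$ and $r\geq2$. For every large $m$, there is a $k$-uniform hypergraph with $m$ edges in which every partition into $r$ parts has a part spanning at least $m/r^k-O_{k,r}(m^{2/3})$ edges.
\end{proposition}

We deduce Theorem \ref{thm:main} from a result on unbalanced bipartitions which takes the degrees into account. Write $e(S)$ for the number of edges inside $S$, and $d(v)$ for the degree of $v$. Given $H=(V,E)$, $p\in[1/2,2/3]$ and $q=1-p$, define the \emph{judicious surplus} and a weighted average degree by
\[
\js(H)=\max_{S\subseteq V}\ \min\{p^km-e(S),\ q^km-e(V\setminus S)\},\qquad \bar d=\frac1m\sum_{v\in V}d(v)^2 .
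\]

\begin{theorem}\label{thm:two}
For every $k\geq4$ there are $c,m_0>0$ such that, for all $p\in[1/2,2/3]$, every $k$-uniform hypergraph $H$ with $m\geq m_0$ edges satisfies
\[
\js(H)\geq c\Big(\bar d+\frac{m}{\sqrt{\bar d}}\Big)\geq cm^{2/3}.
\]
\end{theorem}

\section{Proof ideas}\label{sec:ideas}

The two terms in Theorem \ref{thm:two} come from different arguments. With $z_+=\max\{z,0\}$, we prove the following two results for $k\geq4$, with implied constants depending only on $k$.

\begin{theorem}\label{thm:sparse}
We have $m/\sqrt{\bar d}=O(\js(H)_++\bar d)$.
\end{theorem}

\begin{theorem}\label{thm:dense}
If $m$ is sufficiently large in terms of $k$, then $\js(H)=\Omega(\bar d)$.
\end{theorem}

\subsection{First main idea: a random step adapted to the spectrum}

Janzer and Portier \cite{JP} reveal a random partial cut, which leaves a random quadratic form on the other vertices. From the fluctuation of this form they build vectors for a semidefinite program, and they round these vectors with an error that is quadratic in the inner products. Our proof of Theorem \ref{thm:sparse} follows this scheme, after a reduction to small degrees and codegrees in the spirit of \cite{CFKS}.

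The difficulty is that different vertices may have very similar links. We measure this by the eigenvalues of a Gram matrix of the links. If eigenvalues about $b$ times the diagonal carry much of the hypergraph, we replace the independent partial cut by a Gaussian step which has variance $b$ in the top eigenspaces. All error terms then grow by a factor of $b$, while the gain grows by $b^{3/2}$. The spare factor pays for pigeonholing over $b$, so not even a logarithm is lost. The two sides also stay nearly balanced, and the remaining imbalance costs only a second-order term.

\subsection{Second main idea: a deletion process with an exact identity}

Theorem \ref{thm:dense} must cope with vertices of degree $\Omega(m)$, for which there is no concentration. We start with $S=V$ and delete vertices in random order until $e(S)\leq p^km$. Random orders were used for Property B by Pluh\'ar \cite{Pl} and by Cherkashin and Kozik \cite{CK}. It remains to show that a given edge $f$ is deleted entirely with probability less than $q^k$.

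If a proportion $\theta$ of the vertices remains, then $e(S)/\theta^k$ behaves as a martingale. So the stopping time $\tau$ would satisfy $\E\tau^{-k}=p^{-k}$, were it not that the last deletion overshoots. We restore this identity exactly, by sometimes stopping early and deleting one further, suitably chosen vertex. Now deleting $f$ also destroys the edges meeting $f$, which makes the process stop sooner. This gain must be compared with a loss, which comes from vertices of $f$ being deleted last. After reweighting the outcomes by a function of $\tau$, the gain is the larger of the two for every $k\geq4$.

\subsection{Organization of this paper}

Section \ref{sec:prelim} contains two short lemmas. We prove Theorem \ref{thm:sparse} in Section \ref{sec:sparse} and Theorem \ref{thm:dense} in Section \ref{sec:dense}. The results of the introduction are deduced in Section \ref{sec:main}, and Section \ref{sec:remarks} has some questions. The reweighting function is constructed in Appendix \ref{app}.

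\section{Preliminaries}\label{sec:prelim}

\textbf{Notation.}
Hypergraphs have no repeated edges. Throughout, $k\geq4$, $p\in[1/2,2/3]$, $q=1-p$, and implied constants depend only on $k$ unless indicated. We write $d(I)$ for the number of edges containing a set $I$. For $x\in\mathbb R^V$, let $x^I=\prod_{v\in I}x_v$ and $e(x)=\sum_{f\in E}x^f$. A scalar added to a vector is added to every coordinate. The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$, and $[K]=\sum_{u\neq v}K_{uv}^2$. We use the inequalities of Efron--Stein, Harris and Hoeffding, and the Gaussian Poincar\'e inequality $\Var h(g)\leq\|\Sigma\|\,\E\|\nabla h(g)\|^2$ for $g\sim N(0,\Sigma)$; see \cite{BLM}.

\medskip
The first lemma is an instance of pipage rounding \cite{AS}. Similar arguments are applied to judicious partitions in \cite{LZ1,LZ2}.

\begin{lemma}\label{lem:pipage}
Let $x\in[0,1]^V$, and suppose that $d(v)\leq\Delta$ whenever $0<x_v<1$. Then some $S\subseteq V$ has $e(S)\leq e(x)+\Delta$ and $e(V\setminus S)\leq e(1-x)+\Delta$.
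\end{lemma}

\begin{proof}
Suppose that $x_u$ and $x_v$ are both fractional. Choose a direction $(a,b)\neq0$ in these two coordinates with $ab\leq0$, along which $e(x)$ has derivative zero. Choose its sign so that $e(1-x)$ has nonpositive derivative. Both functions are concave along this line, so neither increases as we move until a coordinate becomes integral. Repeat this until at most one fractional coordinate is left, and round that one arbitrarily.
\end{proof}

The second lemma is the fourth-moment case of the iterated noncommutative Khintchine inequality \cite{HP}. A \emph{flattening} of a tensor is the matrix obtained by using some of its indices for the rows and the others for the columns.

\begin{lemma}\label{lem:fourth}
Let $T$ be a real $4$-tensor whose flattenings $1|234$, $13|24$, $14|23$ and $134|2$ have operator norm at most $\lambda$. Let $z,z'$ be independent standard Gaussian vectors, and let $B_{uv}=\sum_{w,x}T_{uvwx}z_wz'_x$. Then $\E\|BB^{\top}\|_F^2\leq9\lambda^2\|T\|_F^2$.
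\end{lemma}

\begin{proof}
For a matrix $Y=\sum_iz_iY_i$, Wick's formula gives
\[
\E\|YY^\top\|_F^2=\Big\|\sum_iY_iY_i^\top\Big\|_F^2+\Big\|\sum_iY_i^\top Y_i\Big\|_F^2+\sum_{i,j}\tr\big((Y_iY_j^\top)^2\big).
\]
The third term is at most $\sum_{i,j}\|Y_iY_j^\top\|_F^2$, which equals the second. So the total is at most $3\|ZZ^\top\|_F^2$, where $Z$ is one of the two matrices obtained by adding $i$ to the row or to the column index. Apply this to $z$ and then to $z'$, and use $\|ZZ^\top\|_F\leq\|Z\|\,\|Z\|_F$.
\end{proof}

\section{A spectral bound: proof of Theorem \ref{thm:sparse}}\label{sec:sparse}

Let $\Delta=2\bar d$ and $N=m/\Delta$. We may assume that $N\geq100$, as otherwise $m=O(\bar d)$. Let $W$ be the set of vertices of degree at most $\Delta$. The degrees of the other vertices sum to at most $m\bar d/\Delta$, so $e(W)\geq m/2$. Let
\[
\mathcal G(\xi)=\frac{e(p+\xi)}{p^{k-1}}+\frac{e(q-\xi)}{q^{k-1}}-m,
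\]
and let $F$ be its even part, that is,
\[
F(\xi)=\sum_{|I|\geq2\text{ even}}\big(p^{1-|I|}+q^{1-|I|}\big)\,d(I)\,\xi^I .
\]
Call a polynomial $\varphi(\xi)=\sum_{I\neq\emptyset}c_I\xi^I$ \emph{local} if $|c_I|\leq d(I)$ for all $I$. On $[-1,1]^V$, a local polynomial has $\partial_I\varphi=O(d(I))$, and so $\|\nabla\varphi\|^2=O(m\Delta)$. Vectors indexed by a subset of $V$ are extended by zeros.

\subsection{Balancing the two sides}

The following lemma turns a negative value of $F$ into a judicious partition.

\begin{lemma}\label{lem:balance}
Let $\xi\in[-\frac1{10},\frac1{10}]^W$ be a random vector with $\E\varphi(\xi)^2\leq m\lambda$ for every local $\varphi$. Then $\E F(\xi)\geq-O(\js(H)_++\Delta+\lambda)$.
\end{lemma}

\begin{proof}
Multiply $\xi$ by a uniformly random sign. Then, independently for each $v\notin W$, set the $v$-th coordinate to $q$ with probability $p$ and to $-p$ otherwise. Call the resulting vector $\zeta$. By multilinearity $\E\mathcal G(\zeta)=\E F(\xi)$, and by Efron--Stein $\E\varphi(\zeta)^2=O(m\lambda+m\Delta)$ for every local $\varphi$. For $|t|\leq1/10$, put
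\[
\alpha(t)=\frac{e(p+\zeta+t\ind_W)}{p^{k-1}}-pm,\qquad \beta(t)=\frac{e(q-\zeta-t\ind_W)}{q^{k-1}}-qm .
\]
Since $e(W)\geq m/2$, we have $\alpha'-\beta'\geq c_1m$ for a constant $c_1>0$. Also $\alpha'',\beta''=O(m)$. Both $Y=\alpha(0)-\beta(0)$ and $Y'=\alpha'(0)+\beta'(0)$ vanish at $\zeta=0$, so they are bounded multiples of local polynomials in $\zeta$.

If $|Y|\leq c_1m/10$, then for some $t=O(|Y|/m)$ we have
\[
\alpha(t)=\beta(t)=\tfrac12\mathcal G(\zeta)+O\big((Y^2+Y'^2)/m\big).
\]
All fractional coordinates of $p+\zeta+t\ind_W$ lie in $W$, so Lemma \ref{lem:pipage} gives $\alpha(t)\geq-O(\js(H)_++\Delta)$. Hence
\[
\mathcal G(\zeta)\geq-O\big(\js(H)_++\Delta+(Y^2+Y'^2)/m\big).
\]
This also holds if $|Y|>c_1m/10$, because $\mathcal G(\zeta)\geq-m$. Now take expectations.
\end{proof}

\subsection{Cleaning}

Let $D=\delta\sqrt\Delta$, where $\delta\in(0,1)$ is a small constant. Implied constants in this section do not depend on $\delta$. Note that $DN=\delta m/\sqrt\Delta$.

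Take a maximal family of disjoint pairs $uv\subseteq W$ with $d(uv)>D$. Suppose that it has at least $N/16$ pairs. Then it has a subfamily whose codegrees sum to some $h$ with $DN/16\leq h\leq DN/16+\Delta$. Independently for each pair in this subfamily, let $\xi_u=-\xi_v=\pm1/10$ at random. An edge containing $i$ of the pairs contributes $p^{k-2i}(p^2-1/100)^i$ to $\E\,e(p+\xi)$, and similarly for $q$. Thus $\E F(\xi)=\E\mathcal G(\xi)\leq-\Omega(h)$. A local polynomial in $\xi$ has mean $O(h)$ and variance $O(m\Delta)$. Since $h^2/m=O(\delta DN+\Delta)$, Lemma \ref{lem:balance} gives $DN=O(\js(H)_++\Delta+\delta DN)$. This proves the theorem if $\delta$ is small.

So we may assume that the family has fewer than $N/16$ pairs. Deleting their vertices from $W$ leaves a set $U$ with $e(U)\geq3m/8$, in which every pair has codegree at most $D$. Put
\[
s=\js(H)_++\Delta+DN .
\]
It suffices to prove that $s=\Omega(m/\sqrt\Delta)$, as the term $DN$ can then be absorbed by taking $\delta$ small.

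Define a symmetric tensor on $U$ by $T_{uvwx}=d(\{u,v,w,x\})$ if the four indices are distinct, and $T_{uvwx}=0$ otherwise. Let $\Lambda=\|T\|_F^2$, so that $\Lambda\geq e(U)$, and let $\rho=100\Lambda^2/(mN)$. While some $u\in U$ has $\sum_{v,w,x}T_{uvwx}^2>\rho$, delete it from $U$ and update $T$, $\Lambda$ and $\rho$. Each deletion increases $1/\Lambda$ by more than $100/(mN)$. After $\lceil N/25\rceil\leq N/8$ deletions we would have both $1/\Lambda>4/m$ and $e(U)\geq m/4$, which is impossible. So the procedure stops earlier, with $\Lambda\geq m/4$. Consequently
\begin{equation}\label{eq:clean}
\Lambda/\sqrt\rho=m/(10\sqrt\Delta),\qquad \Lambda/\rho\leq N,\qquad \rho\geq\Delta\geq D^2 .
\end{equation}
For the rest of this section, all vectors, matrices and derivatives are indexed by $U$.

\subsection{Gaussian steps}

Let $K$ be positive semidefinite with diagonal entries at most $1$. Let $g$ be a centred Gaussian vector with unit variances and $\E g_ug_v=K_{uv}$ for $u\neq v$, and put $\sigma(K)=(\sin g_v)_{v\in U}$. The next lemma is a smooth version of the rounding theorem of Janzer and Portier \cite[Theorem 2.1]{JP}.

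\begin{lemma}\label{lem:step}
Let $\varphi$ be local, $\sigma=\sigma(K)$ and $\|x\|_\infty+|t|\leq1$. Then
\begin{align}
\E\varphi(x+t\sigma)-\varphi(x)&=\frac{t^2}{2\ee}\langle K,\nabla^2\varphi(x)\rangle+O(D[K]),\label{eq:mean}\\
\E\big(\varphi(x+t\sigma)-\varphi(x)\big)^2&=O\big(mD[K]+(1+\|K\|)m\Delta\big).\label{eq:second}
\end{align}
\end{lemma}

\begin{proof}
For $1\leq|I|\leq k$, writing the sines as exponentials gives
\[
\E\sigma^I=(2\mathrm i)^{-|I|}\ee^{-|I|/2}\sum_{\eta\in\{\pm1\}^I}\eta^I\exp\Big(-\sum_{uv\subseteq I}\eta_u\eta_vK_{uv}\Big).
\]
Expand the last exponential to first order. The constant and linear terms cancel unless $I=\{u,v\}$, when they give $K_{uv}/\ee$. The remainder is $O(\sum_{uv\subseteq I}K_{uv}^2)$. Multiplying by $t^{|I|}\partial_I\varphi(x)=O(d(I))$ and summing over $I$ gives \eqref{eq:mean}. We also see that
\begin{equation}\label{eq:crude}
\E\sigma^I=O\Big(\sum_{uv\subseteq I}|K_{uv}|\Big).
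\end{equation}
So the left side of \eqref{eq:mean} is $O(\sum_{uv}d(uv)|K_{uv}|)=O(\sqrt{mD[K]})$. Together with the Poincar\'e inequality, this gives \eqref{eq:second}.
\end{proof}

Let $G_{uu'}=\sum_{v,w,x}T_{uvwx}T_{u'vwx}$. This Gram matrix has trace $\Lambda$ and diagonal entries at most $\rho$. Fix an orthonormal eigenbasis of $G$. The \emph{scale} of an eigenvector with eigenvalue $\lambda$ is $1$ if $\lambda<2\rho$, and otherwise it is the power of two $b$ with $b\rho\leq\lambda<2b\rho$.

Expand $T$ in the fourfold tensor power of this basis, and group the terms by the second smallest of their four scales. The sum of $b^{-1/4}$ over powers of two converges, so for some $b$ the corresponding group has squared norm $\Omega(b^{-1/4}\Lambda)$. Fix this $b$. Let $P$ and $Q$ be the orthogonal projections onto the scales at least $b$ and at most $b$, respectively. As $T$ is symmetric, the tensor $T'=(Q\otimes PQ\otimes P\otimes P)T$ satisfies
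\begin{equation}\label{eq:mu}
\|T'\|_F^2=\mu\Lambda\quad\text{with}\quad\mu=\Omega(b^{-1/4}).
\end{equation}

Call a possibly random positive semidefinite matrix $K'$ \emph{admissible} if its diagonal entries are at most $1$, $\|K'\|\leq b$, and $\E[K']=O(bN)$. The matrix $K=bP$ is admissible. Indeed, it is the identity if $b=1$. Otherwise $K\preceq G/\rho$, and $[K]\leq b\tr K\leq bN$ by \eqref{eq:clean}.

Let $\sigma,\sigma'$ be independent copies of $\sigma(K)$. We realise their Gaussian vectors as $\sqrt bPz$ and $\sqrt bPz'$ plus independent noise in each coordinate, where $z,z'$ are standard Gaussian vectors. For $t,t'\in[0,1/30]$, put
\[
\xi=t\sigma+t'\sigma',\qquad M=\nabla^2F(\xi)-\E\nabla^2F(\xi).
\]

\begin{claim}\label{cl:lower}
If $K'$ is an admissible function of $z$ and $z'$, then $\E\langle K',M\rangle\geq-O(bs)$.
\end{claim}

\begin{proof}
First let $\Sigma$ be admissible and deterministic. Apply Lemmas \ref{lem:balance} and \ref{lem:step} to the vector $\sigma(\mathrm{Id}-\Sigma/b)/10$. Since $\nabla^2F$ has zero diagonal, we get $\langle\Sigma,\nabla^2F(0)\rangle\leq O(bs)$. The bound \eqref{eq:crude} also holds for $\E\xi^I$, so
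\[
\langle\Sigma,\E\nabla^2F(\xi)-\nabla^2F(0)\rangle=O\Big(\sum_{f\in E}\ \sum_{uv,\,wx\subseteq f\cap U}|\Sigma_{uv}||K_{wx}|\Big)=O(D[\Sigma]+D[K]).
\]
Hence, for all $t,t'\in[0,1/30]$,
\begin{equation}\label{eq:fixed}
\langle\Sigma,\E\nabla^2F(\xi)\rangle\leq O(bs).
\end{equation}

Now let $\xi'=\xi+\sigma(K')/30$, using fresh randomness for the last step. Applying \eqref{eq:second} to each of the three steps, we obtain $\E\varphi(\xi')^2=O(mbs)$ for every local $\varphi$. So $\E F(\xi')\geq-O(bs)$ by Lemma \ref{lem:balance}. By \eqref{eq:mean} and \eqref{eq:fixed}, each of the first two steps increases the mean of $F$ by at most $O(bs)$. Applying \eqref{eq:mean} to the third step therefore gives $\E\langle K',\nabla^2F(\xi)\rangle\geq-O(bs)$. Subtract \eqref{eq:fixed} for the admissible matrix $\Sigma=\E K'$.
\end{proof}

\subsection{Choosing the last step}

It remains to find an admissible matrix which is very negatively correlated with $M$.

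\begin{proof}[Proof of Theorem \ref{thm:sparse}]
As $F$ is even and $\xi$ is symmetric, the third derivatives of $F$ at $\xi$ have mean zero. The fourth derivatives are $O(T_{uvwx})$. Two applications of the Poincar\'e inequality thus give
\begin{equation}\label{eq:fluct}
\E\|M\|_F^2=O(b^2\Lambda).
\end{equation}

Let $B_{uv}=\sum_{w,x}T'_{uvwx}z_wz'_x$. The coefficient of $tt'$ in $M_{uv}$ is $(p^{-3}+q^{-3})\sum_{w,x}T_{uvwx}\sigma_w\sigma'_x$, and Gaussian integration by parts gives $\E\,\sigma z^\top=\sqrt{b/\ee}\,P$. So $\E\langle B,M\rangle$ is a polynomial in $t,t'$ of degree at most $k$, in which $tt'$ has coefficient $(p^{-3}+q^{-3})b\mu\Lambda/\ee$. All norms on such polynomials are equivalent, so we can fix $t,t'\in[0,1/30]$ with
\begin{equation}\label{eq:corr}
|\E\langle B,M\rangle|=\Omega(b\mu\Lambda).
\end{equation}

By the choice of $Q$, the flattenings $1|234$ and $134|2$ of $T'$ have norm at most $\sqrt{2b\rho}$. The flattenings $13|24$ and $14|23$ of $T$ have row and column sums $O(D)$, so those of $T'$ have norm $O(D)=O(\sqrt\rho)$. The slice of $T'$ with first index $u$ has squared Frobenius norm at most $(QGQ)_{uu}\leq G_{uu}\leq\rho$. Apply Lemma \ref{lem:fourth} to $T'$ and to each of these slices. Writing $B_u$ for the rows of $B$, we get
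\begin{equation}\label{eq:moments}
\E\|BB^\top\|_F^2=O(b\rho\Lambda),\qquad\sum_u\E\|B_u\|^4=O(\rho\Lambda).
\end{equation}

Let $L=C_1/\mu^2$ for a large constant $C_1$. Obtain $B'$ from $B$ by setting to zero first the singular values exceeding $\sqrt{Lb\rho}$, and then the rows $u$ with $\|B_u\|^2>L\rho$. By \eqref{eq:moments}, $\E\|B-B'\|_F^2=O(\Lambda/L)$. By \eqref{eq:fluct} and Cauchy--Schwarz, \eqref{eq:corr} remains true for $B'$ if $C_1$ is large enough.

The matrix $A=B'/\sqrt{L\rho}$ has rows of length at most $1$. It satisfies $AP=A$, $\|A\|^2\leq b$ and $\E\|A\|_F^2\leq\Lambda/\rho\leq N$. Hence, for $|\eps|\leq1$, the matrix
\[
K'=\tfrac14(\sqrt bP+\eps A)(\sqrt bP+\eps A)^\top=\tfrac14\big(K+\eps\sqrt b(A+A^\top)+\eps^2AA^\top\big)
\]
is admissible. Put $\Theta=b^{3/2}\mu^2\Lambda/\sqrt\rho$. We have $\E\langle K,M\rangle=0$ and $\sqrt b\,|\E\langle A,M\rangle|=\Omega(\Theta)$. Moreover, $\E\langle AA^\top,M\rangle=O(\Theta)$ by \eqref{eq:fluct}, \eqref{eq:moments} and Cauchy--Schwarz. So if $\eps$ is a small constant of the right sign, then $\E\langle K',M\rangle\leq-\Omega(\Theta)$. By \eqref{eq:clean} and \eqref{eq:mu}, $\Theta=\Omega(bm/\sqrt\Delta)$. Claim \ref{cl:lower} now gives $s=\Omega(m/\sqrt\Delta)$, as required.
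\end{proof}

\section{The deletion process: proof of Theorem \ref{thm:dense}}\label{sec:dense}

As in \cite{BS97}, when some degrees are very large we put all vertices of small degree into the first part with a common probability $t$. This leads to the following setting. Let $V$ be a finite set with weights $a_I\geq0$ on its subsets of size at most $k$. For $S,f\subseteq V$ and $t\in[0,1]$, let
\[
X(S,t)=\sum_{I\subseteq S}a_It^{k-|I|},\qquad z(f)=\sum_{I\cap f\neq\emptyset}a_I .
\]
The weights are \emph{diffuse} if $a_I=0$ whenever $|I|=k$. They are \emph{$\delta$-light} if $z(\{v\})\leq\delta$ for all $v$. The key result of this section is the following.

\begin{lemma}\label{lem:key}
There is $\delta=\delta(k)\in(0,1/k)$ with the following property. Let $X(V,1)=(1+\gamma)p^{-k}$, where $0\leq\gamma\leq1/10$. Then there is a random pair $(S,t)$ with $X(S,t)\leq1$ such that
\[
\E\big[\ind_{f\cap S=\emptyset}\,(1-t)^{k-|f|}\big]\leq q^k-\Omega(z(f))+O(\gamma)
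\]
holds for all $|f|\leq k-1$ if the weights are diffuse, and for all $|f|\leq k$ if they are $\delta$-light.
\end{lemma}

Until the lemma is proved, we assume that the weights are diffuse or $\delta$-light. We also fix a set $f$ as in its statement.

\subsection{The process}

Write $\dot X=t\,\partial X/\partial t$. Each term of $X$ has total degree $k$, so
\begin{equation}\label{eq:euler}
\dot X(S,t)+\sum_{v\in S}\big(X(S,t)-X(S\setminus v,t)\big)=kX(S,t).
\end{equation}
Call $(S,\theta)$ \emph{safe} if $X(S,\theta)\leq1$, and in that case put $\psi(S,\theta)=0$. If it is unsafe, put
\[
\pi_v(S,\theta)=\frac1k\big(1-X(S\setminus v,\theta)\big)_+,\qquad\psi(S,\theta)=1-\sum_{v\in V}\pi_v(S,\theta).
\]
Here $\pi_v=0$ for $v\notin S$, and $k\pi_v\leq1-X(S\setminus v,\theta)/X(S,\theta)$. So $\psi\geq0$ by \eqref{eq:euler}. Each $\pi_v$ is nonincreasing in $S$ and $\theta$, and hence $\psi$ is nondecreasing.

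Give the vertices independent uniform labels in $(0,1)$, and let $S_\theta$ be the set of vertices with label less than $\theta$. We think of $\theta$ as decreasing from $1$. Given the labels, $(S_\theta,\theta)$ is safe exactly on an interval $[0,\theta_0]$. On $(\theta_0,1]$, each $\pi_v(S_\theta,\theta)$ is nonincreasing and left-continuous. So we can choose a time $\tau$, and \emph{mark} at most one vertex, in such a way that
\[
\Pb(\tau\geq\theta\text{ and $v$ is marked}\mid\text{labels})=\pi_v(S_\theta,\theta)\qquad(\theta_0<\theta\leq1).
\]
With the remaining probability, $\tau=\theta_0$ and no vertex is marked. Then
\begin{equation}\label{eq:cdf}
\Pb(\tau<\theta\mid\text{labels})=\psi(S_\theta,\theta)\qquad(0<\theta\leq1).
\end{equation}
Let $S^*$ be $S_\tau$ without the marked vertex. A marked vertex $v$ almost surely has $\pi_v(S_\tau,\tau)>0$, so $(S^*,\tau)$ is safe. Write $T(S)$ for the largest $t\leq1$ such that $(S,t)$ is safe, and let $t^*=T(S^*)\geq\tau$. The pair in Lemma \ref{lem:key} will be $(S^*,t^*)$, reweighted by a function of $\tau$.

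Let $\tau_f$ be the corresponding time for the process on $V\setminus f$, and let $R_\theta=S_\theta\setminus f$. For $v\in f$, we use the following functions of $(R,\theta)$, where $R\subseteq V\setminus f$:
\begin{gather*}
A=X(R,\theta),\qquad B=X(R\cup v,\theta),\qquad Z=B-A,\qquad G_v=(B-1)_+-(A-1)_+,\\
b_v=k\big(\psi(R\cup v,\theta)-\psi(R,\theta)\big),\qquad\rho_v=(1-A)\ind_{A\leq1<B}.
\end{gather*}
We write $A_w,B_w,Z_w$ for the values at $(R\setminus w,\theta)$. Inside expectations, $R=R_\theta$ and $X=X(S_\theta,\theta)$. Finally, let
\[
\Gamma(\theta)=\theta^{-k}\,\E\big[(X-1)_+-(A-1)_+\big],\qquad Q_v(\theta)=\theta^{1-k}\,\E G_v,\qquad Q=\sum_{v\in f}Q_v .
\]
The function $\Gamma$ will measure the gain described in Section \ref{sec:ideas}, and $Q$ will measure the loss.

\begin{lemma}\label{lem:identities}
We have $\E\tau^{-k}=X(V,1)$, and for almost every $\theta$,
\[
\Gamma'(\theta)=k\theta^{-k-1}\big(\Pb(\tau<\theta)-\Pb(\tau_f<\theta)\big)\geq0,\qquad Q_v'(\theta)=\theta^{-k}\,\E b_v\geq0 .
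\]
Moreover, $0\leq Q\leq\Gamma$, $\Gamma(0+)=0$ and $\Gamma(3/4)=\Omega(z(f))$.
\end{lemma}

\begin{proof}
For $h(S,\theta)$ Lipschitz in $\theta$, let $\mathcal Dh=\dot h+\sum_{w\in S}(h(S,\theta)-h(S\setminus w,\theta))$. Differentiating the product measure gives $\theta\frac{d}{d\theta}\E h(S_\theta,\theta)=\E\,\mathcal Dh$. By \eqref{eq:euler}, for almost every $\theta$,
\[
\mathcal D(X-1)_+=\ind_{X>1}\Big(kX-\sum_w\big(1-X(S\setminus w,\theta)\big)_+\Big)=k(X-1)_++k\psi .
\]
So by \eqref{eq:cdf}, the function $\theta^{-k}\E(X-1)_+$ has derivative $k\theta^{-k-1}\Pb(\tau<\theta)$. This function tends to $0$ as $\theta\to0$, because for small $\theta$ every unsafe set has more than $k$ vertices. Integrating over $(0,1)$ gives $X(V,1)-1=\E\tau^{-k}-1$. The same computation on $V\setminus f$ gives the formula for $\Gamma'$ and shows that $\Gamma(0+)=0$. Both $\Gamma'$ and $b_v$ are nonnegative since $\psi$ is monotone.

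On $V\setminus f$ we have $\mathcal DA=kA$ and $\mathcal DZ=(k-1)Z$. Hence
\[
\mathcal D(B-1)_+-k(B-1)_+=\ind_{B>1}\Big(k-Z-\sum_{w\in R}(1-B_w)_+\Big)=k\psi(R\cup v,\theta)-G_v .
\]
It follows that $\mathcal DG_v=(k-1)G_v+b_v$, which is the formula for $Q_v'$.

Next, $X-A$ is at least the sum of the quantities $Z$ belonging to the vertices $v\in f\cap S_\theta$. By convexity, $(X-1)_+-(A-1)_+\geq\sum_{v\in f\cap S_\theta}G_v$, and taking expectations gives $\Gamma\geq Q$.

Finally, $(X-1)_+-(A-1)_+\geq(X-A)(X-1)_+/X(V,1)$. Both $X-A$ and $(X-1)_+$ are nondecreasing in $S_\theta$, so Harris's inequality gives $\Gamma(\theta)\geq z(f)(\theta^k-p^k)$.
\end{proof}

\subsection{The probability of deleting a given set}

Let $\lambda=(1-T(R))/(1-\theta)$ if $|f|<k$ and $(R,\theta)$ is safe, and let $\lambda=1$ otherwise. Note that $0\leq\lambda\leq1$. Put
\[
\ell_v=\lambda\Big(2b_v+(|f|-1)\frac{\theta}{1-\theta}\rho_v\Big).
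\]

\begin{lemma}\label{lem:decomp}
For every measurable $g:(0,1]\to[0,\infty)$,
\[
\E\big[g(\tau)\ind_{f\cap S^*=\emptyset}(1-t^*)^{k-|f|}\big]\leq\E\big[g(\tau_f)(1-\tau_f)^k\big]+\frac1k\sum_{v\in f}\int_0^1g(\theta)(1-\theta)^{k-1}\,\E\ell_v\,d\theta .
\]
\end{lemma}

\begin{proof}
This is clear if $f=\emptyset$, so let $j=|f|\geq1$. There are three ways to have $f\cap S^*=\emptyset$.

\emph{The time $\tau$ is less than all labels in $f$.} Below these labels, $\tau$ and $\tau_f$ have the same conditional law by \eqref{eq:cdf}. As $\tau_f$ is independent of the labels in $f$ and $t^*\geq\tau$, this case contributes at most the first term.

\emph{The time $\tau$ is the smallest label in $f$.} If this label belongs to $v$, the density of the event at $\tau=\theta$ is $(1-\theta)^{j-1}\E b_v/k$, again by \eqref{eq:cdf}.

\emph{Some $v\in f$ is marked, and $f\cap S_\tau=\{v\}$.} If $\tau=1$, then $j=1$ and $t^*=1$, which contributes nothing. Otherwise the event comes from a growth of $\pi_v(S_\theta,\theta)$ as $\theta$ decreases. The continuous growth and the jumps at labels of vertices $w\notin f$ together have density $(1-\theta)^{j-1}\E c_v/k$, where
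\[
c_v=\dot A\,\ind_{A\leq1<B}+\sum_{w\in R}\big((1-A_w)_+-(1-A)_+\big)\ind_{B_w>1}.
\]
Here $R$ is the set just before the jump. The probability $\theta$ that $v$ is present cancels with a factor $1/\theta$, which comes from $\partial A/\partial\theta=\dot A/\theta$ or from conditioning on $w\in R$. The jump at the label of each of the other $j-1$ vertices of $f$ has density at most $\theta(1-\theta)^{j-2}\E\rho_v/k$.

In the last two cases $S^*\subseteq R$, so $(1-t^*)^{k-j}\leq\lambda(1-\theta)^{k-j}$, and we insert this factor inside the expectations. It remains to show that $c_v\leq b_v$. If $B\leq1$, both vanish. If $A>1$, then $b_v=\sum_w((1-A_w)_+-(1-B_w)_+)\geq c_v$.

Suppose that $A\leq1<B$, and let $\alpha=\rho_v/Z<1$. Then $1=A+\alpha Z$, so $1-B_w\leq(A-A_w)+\alpha(Z-Z_w)$. Sum this over those $w$ with $B_w\leq1$, using $\mathcal DA=kA$ and $\mathcal DZ=(k-1)Z$. We get
\[
\sum_{w\in R}(1-B_w)_+\leq(kA-c_v)+(k-1)\rho_v-\alpha\dot Z .
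\]
Therefore
\begin{equation}\label{eq:bc}
b_v=k-\rho_v-\sum_{w\in R}(1-B_w)_+\geq c_v+\alpha\dot Z\geq c_v,
\end{equation}
which completes the proof.
\end{proof}

For diffuse weights, we bound the term with $\rho_v$ in one way for $k\leq9$ and in another for $k\geq10$. The first bound uses the following constants.
\[
\begin{array}{c|cccccc}
k&4&5&6&7&8&9\\\hline
\mu_k&1.2&1.2&1.4&1.6&1.7&1.8\\
C_k&2.017&2.18&2.58&3.13&3.65&4.23
\end{array}
\]

\begin{lemma}\label{lem:diffuse}
Suppose that the weights are diffuse and $|f|\leq k-1$.
\begin{enumerate}
\item[(i)] If $k\leq9$, then $\ell_v\leq C_kb_v$.
\item[(ii)] For every $k$, we have $\theta^{1-k}(1-\theta)\,\E[\lambda\rho_v]\leq\int_\theta^1(1-s)\,dQ_v(s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume that $\lambda\rho_v>0$. Then $A<1<B$ and $X(R,T(R))=1$. Let $\zeta=T(R)/\theta$. As $(\zeta^i-1)/i$ increases with $i$, we have $\rho_v\leq\dot A(\zeta^k-1)/k$. Diffuse weights have $\dot Z\geq Z$, so \eqref{eq:bc} gives $\dot A\leq b_v-\rho_v$. Hence
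\[
\rho_v\leq b_v(\zeta-1)\,\frac{1+\zeta+\dots+\zeta^{k-1}}{\zeta^k+k-1}.
\]
By AM--GM, $\zeta^i\leq(4/3)^i\big(\frac ik(3\zeta/4)^k+1-\frac ik\big)$. Summing over $i$, the numerator is at most
\[
\Big(3-\frac{12}{k}\big(1-(3/4)^k\big)\Big)\zeta^k+\frac{12}{k}\big((4/3)^k-1\big)-3\leq\mu_k\zeta^k+\mu_k(k-1).
\]
Since $1-\lambda=\theta(\zeta-1)/(1-\theta)$, we obtain, with $L=(k-2)\mu_k$,
\[
\ell_v\leq b_v\lambda\big(2+L(1-\lambda)\big)\leq b_v\frac{(2+L)^2}{4L}\leq C_kb_v .
\]

(ii) Where $Z>0$, let $\eta=G_v/Z=1-\min\{1,(1-A)_+/Z\}$. This is nondecreasing in $(R,\theta)$, and $\rho_v\leq Z(1-\eta)$. For a set $I$ with $I\cap f=\{v\}$ and $a_I>0$, let $R^I_s=R_s\cup(I\setminus v)$ and $\eta^I_s=\eta(R^I_s,s)$. Expanding $Z$ as a sum over these sets gives
\[
Q_v(s)=\sum_Ia_I\,\E\eta^I_s,\qquad\theta^{1-k}(1-\theta)\,\E[\lambda\rho_v]\leq\sum_Ia_I\,\E\big[(1-T(R^I_\theta))(1-\eta^I_\theta)\big].
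\]
The last product is read as $0$ when $(R^I_\theta,\theta)$ is unsafe. If it is safe, then $\eta^I_s=1$ for all $s>T(R^I_\theta)\geq\theta$. In both cases the product is at most $\int_\theta^1(\eta^I_s-\eta^I_\theta)\,ds$. So the sum is at most $\int_\theta^1(Q_v(s)-Q_v(\theta))\,ds$, which equals the required integral.
\end{proof}

\subsection{Reweighting}

We use the following normalised functions of $\theta$:
\[
\kappa=p/q\in[1,2],\qquad x=\theta/p,\qquad u=(1-\theta)/q,\qquad y=x^{-k}.
\]
Given a function $g$ of $\theta$, put $\Phi=g+\kappa(y-1)$ and $\omega=(1+\kappa)gu^{k-1}x^k$. The proof of the next lemma is elementary calculus, and is given in Appendix \ref{app}.

\begin{lemma}\label{lem:weights}
There is $\eps=\eps(k)>0$ such that, for every $p$, there are a locally Lipschitz $g\geq0$ and a bounded nonincreasing $\chi\geq0$ on $(0,1]$ with the following properties.
\begin{enumerate}
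\item[(a)] We have $gu^k\leq\Phi$ and $g=O(y)$. Also, $g=\Omega(1)$ wherever $y\leq3/2$.
\item[(b)] We have $\chi\leq d\Phi/dy$ almost everywhere, and $\chi(3/4)=\Omega(1)$.
\item[(c)] If $k\leq9$, then $C_k\omega/k\leq(1-\eps)\chi$. If $k\geq10$, then for all $s\in(0,1)$,
\[
\frac2k\,\omega(s)+\frac{k-2}{k}(1-s)\int_0^s\frac{\omega(\theta)}{(1-\theta)^2}\,d\theta\leq(1-\eps)\chi(s).
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:key}]
By Lemma \ref{lem:identities}, $\E y(\tau)=1+\gamma$. So $\mathcal N=\E g(\tau)$ is bounded above and below by positive constants, by (a) and Markov's inequality. Let $(S,t)$ have the law of $(S^*,t^*)$ under the probability measure with density $g(\tau)/\mathcal N$. We need to bound $\mathcal N_f/\mathcal N$, where $\mathcal N_f$ is the left side in Lemma \ref{lem:decomp}. That lemma and (a) give
\[
q^{-k}\mathcal N_f\leq\E\Phi(\tau_f)+p^k\mathcal L,\qquad\text{where}\quad\mathcal L=\frac1k\sum_{v\in f}\int_0^1\omega\,\theta^{-k}\,\E\ell_v\,d\theta .
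\]
By Lemma \ref{lem:identities} and (b),
\[
\E\Phi(\tau)-\E\Phi(\tau_f)=p^k\int_0^1\frac{d\Phi}{dy}\,d\Gamma\geq p^k\int_0^1\chi\,d\Gamma .
\]
Since $\E\Phi(\tau)=\mathcal N+\kappa\gamma$, we obtain
\begin{equation}\label{eq:master}
q^{-k}\mathcal N_f\leq\mathcal N+\kappa\gamma-p^k\Big(\int_0^1\chi\,d\Gamma-\mathcal L\Big).
\end{equation}

Suppose that the weights are diffuse and $|f|\leq k-1$. Recall that $Q_v'=\theta^{-k}\E b_v$. If $k\leq9$, then Lemma \ref{lem:diffuse}(i) and (c) give $\mathcal L\leq(1-\eps)\int\chi\,dQ$. If $k\geq10$, the same bound follows from Lemma \ref{lem:diffuse}(ii) and (c), after changing the order of integration.

Now suppose that the weights are $\delta$-light. Property (c) implies $2\omega/k\leq(1-\eps)\chi$, so the terms $2b_v$ contribute at most $(1-\eps)\int\chi\,dQ$ to $\mathcal L$. Also $Z\leq\delta$, and so $\sum_v\rho_v\leq z(f)\ind_{1-\delta<A\leq1}$. Let $P(\theta)=\Pb(1-\delta<A\leq1)$. As $\omega/(1-\theta)=O(1)$, the terms $\rho_v$ contribute $O(z(f)\int_0^1\theta^{1-k}P\,d\theta)$.

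We have $\E A=a\theta^k$ with $1\leq a=O(1)$, and $\Var A=O(\delta)$ by Efron--Stein. Markov's inequality gives $P=O(\theta^k)$, and so $\theta^{1-k}P=O(P^{1/k})$. Chebyshev's inequality gives $P=O(\delta^{1/3})$ outside a set of measure $O(\delta^{1/3})$. Thus $\mathcal L\leq(1-\eps)\int\chi\,dQ+O(\delta^{1/(3k)})z(f)$.

Finally, $\chi$ is nonincreasing and $Q\leq\Gamma$, so $\int\chi\,dQ\leq\int\chi\,d\Gamma$. Moreover, $\int\chi\,d\Gamma\geq\chi(3/4)\Gamma(3/4)=\Omega(z(f))$. If $\delta$ is small enough, the bracket in \eqref{eq:master} is therefore $\Omega(z(f))$ in both cases. Dividing by $\mathcal N$ completes the proof.
\end{proof}

We now return to the hypergraph $H=(V,E)$.

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Let $\delta$ be as in Lemma \ref{lem:key}. Suppose first that all degrees are at most $\delta m/2^{k+1}$. Give every edge the weight $(1+\gamma)/(p^km)$. These weights are $\delta$-light, and $z(f)\geq\sum_{v\in f}d(v)/(km)$. Summing the bound of Lemma \ref{lem:key} over $f\in E$, we find a set $S$ with
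\[
e(S)\leq\frac{p^km}{1+\gamma},\qquad e(V\setminus S)\leq q^km-\Omega(\bar d)+O(\gamma m).
\]
Since $\bar d\leq km$, we may take $\gamma$ to be a small constant multiple of $\bar d/m$. This gives $\js(H)=\Omega(\bar d)$.

Suppose instead that some vertex $v_0$ has larger degree. It suffices to show that $\js(H)=\Omega(m)$. Let $V_0$ be the set of vertices of degree more than $m^{1-1/(2k)}$. For large $m$, it contains $v_0$. As $|V_0|\leq km^{1/(2k)}$, it spans $O(\sqrt m)$ edges. Let $E'$ be the set of all other edges, and let each $f\in E'$ contribute $(1+\gamma)/(p^k|E'|)$ to the weight of $f\cap V_0$. These weights on $V_0$ are diffuse, and $z(f\cap V_0)=\Omega(1)$ for the $\Omega(m)$ edges $f\in E'$ containing $v_0$.

Given a pair $(S,t)$, define $\mathbf x\in[0,1]^V$ to be $\ind_S$ on $V_0$ and $t$ elsewhere. Sum the bound of Lemma \ref{lem:key} over the sets $f\cap V_0$ with $f\in E'$. We find a pair for which
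\[
e(\mathbf x)\leq\frac{p^km}{1+\gamma}+O(\sqrt m),\qquad e(1-\mathbf x)\leq q^km-\Omega(m)+O(\gamma m+\sqrt m).
\]
Take $\gamma$ to be a small constant, and apply Lemma \ref{lem:pipage} with $\Delta=m^{1-1/(2k)}$.
\end{proof}

\section{Proofs of the main results}\label{sec:main}

Theorem \ref{thm:two} follows from Theorems \ref{thm:sparse} and \ref{thm:dense}, since one of $\bar d$ and $m/\sqrt{\bar d}$ is at least $m^{2/3}$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $c$ and $m_0$ be as in Theorem \ref{thm:two}, and let $\mu=m/r^k$. Choose $C$ so that $\mu\geq C$ implies $\mu-c\mu^{2/3}\geq m_0$. We split $V$ recursively, ensuring that a set which is to be divided into $j$ parts spans at most $j^k\mu$ edges.

Consider such a set with $j\geq2$. If it spans fewer than $m_0$ edges, divide it into $j$ final parts arbitrarily. Otherwise, apply Theorem \ref{thm:two} to it with $p=\lceil j/2\rceil/j\in[1/2,2/3]$. The two sides are to be divided into $\lceil j/2\rceil$ and $\lfloor j/2\rfloor$ parts, and they satisfy the required bounds. If one of them is a final part, and the set we split spans $j^k\mu'$ edges, then this part spans at most $\mu'-c\mu'^{2/3}$ edges. As $0\leq\mu'\leq\mu$, this is at most $\mu-c\mu^{2/3}$ by convexity.
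\end{proof}

The construction showing tightness is the random hypergraph from \cite{CFKS}.

\begin{proof}[Proof of Proposition \ref{prop:tight}]
Let $n=\lceil m^{1/3}\rceil$, and choose $m$ of the $k$-subsets of $[n]$ uniformly at random. This is possible for large $m$, since $k\geq4$. A fixed set of at least $n/r$ vertices spans at least $m/r^k-O_{k,r}(m/n)$ edges in expectation. By Hoeffding's inequality, it falls short of its expectation by $\sqrt{mn}$ with probability at most $\ee^{-2n}$. So with positive probability this happens for none of the at most $2^n$ sets. Every partition into $r$ parts has a part of size at least $n/r$, and $m/n+\sqrt{mn}=O(m^{2/3})$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\subsection*{Triple systems}
For graphs, the second term in the judicious bound is positive of order $\sqrt m$, and for $k\geq4$ it is negative of order $m^{2/3}$. For $k=3$, Lin and Zeng \cite{LZ1} proved that it is at most $O(m^{2/3})$, and our arguments do not determine its sign. Does every sufficiently large $3$-uniform hypergraph have a bipartition with at most $m/8$ edges in each part?

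\subsection*{Many parts}
The constants in Theorem \ref{thm:main} do not depend on $r$, but we have shown tightness only for fixed $r$. It would be interesting to find the right dependence on $r$. Note also that for $r\geq3$, the $r$-cuts studied in \cite{CFKS,JP,RT} count the edges meeting every part. That is a different objective, and we have not considered it here.

\appendix

\section{Proof of Lemma \ref{lem:weights}}\label{app}

Note that $u+\kappa x=1+\kappa$ and $\kappa x/u=\theta/(1-\theta)$. By AM--GM, $ux^\kappa\leq1$. We write $\Phi'$ for $d\Phi/dy$. In each case below, the size bounds on $g$ in (a) and the bound on $\chi(3/4)$ can be read off from the formulae, so we check only the other conditions.

\subsection*{The case $k=4$}
Let $\Sigma(z)=1+z+z^2+z^3$, and take
\[
g=\frac{\kappa(y-1)}{u^4-1}=\frac{\Sigma(x)}{x^4\Sigma(u)} .
\]
Then $\Phi=gu^4$ and $\omega=(1+\kappa)R$, where $R=\Sigma(x)/\Sigma(1/u)$. The function $\nu(z)=z\Sigma'(z)/\Sigma(z)$ is increasing, and $\nu(z)+\nu(1/z)=3$. Differentiating the two expressions for $gu^4$ gives
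\[
\frac{\Phi'}{\kappa}=1+\frac{1-xR}{u^4-1},\qquad\frac{\Phi'}{\omega}=1-\frac{(1-\theta)\nu(x)+\theta\nu(u)}{4}.
\]

Let $\theta\geq p$. Then $1\leq x\leq1/u$ and $\theta\geq1/2$, so $(1-\theta)\nu(x)+\theta\nu(u)\leq3/2$ and $\Phi'\geq5\omega/8$. Also $d\log R/d\log x=\nu(x)-\frac{\theta}{1-\theta}\nu(1/u)\leq0$, so $\omega$ is nonincreasing in this range.

Let $\theta\leq p$. Since $\nu\leq3/2$ on $(0,1]$, we have $R\leq\max\{1,xu\}^{3/2}$. As $xu\leq(1+\kappa)^2/(4\kappa)$, it follows that $\omega\leq\omega_0:=(1+\kappa)^4/(8\kappa^{3/2})$. The ratio $\omega_0/(2\kappa)$ decreases until $\kappa=5/3$ and then increases. So it is at most $1$ on $[1,4/3]$ and at most $0.91$ on $[4/3,2]$.
\begin{itemize}
\item If $\kappa\leq4/3$, then $xu\leq x^{-1/3}$, and so $xR\leq\sqrt x$. Also $u\leq7/3$. Hence $\Phi'/\kappa\geq1+1/(2\kappa\Sigma(u))>1.01$.
\item If $\kappa\geq4/3$, then $x^2u\leq1$ gives $xR\leq u^{1/4}$. Hence $\Phi'/\kappa\geq15/16>1.01\cdot0.91$.
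\end{itemize}
In both cases $\Phi'\geq0.505\,\omega_0$. So we may take $\chi=0.505\,\omega_0$ for $\theta\leq p$ and $\chi=0.505\,\omega$ for $\theta>p$. Property (c) holds because $C_4/4<0.505$.

\subsection*{The case $5\leq k\leq9$}
Take $g=1/G(y)$, where
\[
G(y)=\int_0^1(1-s+sy)^{\kappa-1}\,ds=\frac{y^\kappa-1}{\kappa(y-1)} .
\]
Then $\Phi=gy^\kappa\geq gu^k$. As $G$ is positive, increasing and concave, $g$ and $\Phi$ are convex in $y$, and $\Phi'\leq\kappa$. So $\chi=\Phi'$ is nonincreasing in $\theta$.

The ratio $yG'/G$ is $\kappa-1$ times the mean of $sy/(1-s+sy)$, where $s$ has density proportional to $(1-s+sy)^{\kappa-1}$. If $y\leq1$, this mean is at most $1/2$. If $y\geq1$, it increases with $\kappa$ and equals $y/(1+y)$ at $\kappa=2$. Therefore
\[
\frac{y\Phi'}{\Phi}\geq\frac{1+\kappa}{2}(1-h)\quad\text{and}\quad\frac{\omega}{2\chi}\leq\frac{u^{k-1}x^{\kappa k}}{1-h},\qquad\text{where }h=\frac{\kappa-1}{\kappa+1}\Big(\frac{y-1}{y+1}\Big)_+\leq\frac13 .
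\]
If $y\leq1$, then $h=0$. Using $x^\kappa\leq\ee^{1-u}$, we get $u^{k-1}x^{\kappa k}\leq\ee(1-1/k)^{k-1}\leq\sqrt{k/(k-1)}$.

If $y\geq1$, we use $\frac{\kappa-1}{\kappa+1}\leq\kappa/5$ and $\frac{y-1}{y+1}\leq\frac12\log y$. Since $k\leq9$, these give $h\leq0.9\kappa\log(1/x)$. Hence $u^{k-1}x^{\kappa k}\leq x^\kappa\leq\ee^{-h/0.9}$. The function $\ee^{-h/0.9}/(1-h)$ is log-convex, and it is less than $1.04<\sqrt{9/8}$ at both ends of $[0,1/3]$.

So $\omega\leq2\sqrt{k/(k-1)}\,\chi$ everywhere. Property (c) follows, as $C_k<\frac12\sqrt{k(k-1)}$ for $5\leq k\leq9$.

\subsection*{The case $k\geq10$}
Take $g=(\kappa-(\kappa-1)y)_+$ and $\chi=1$. Then $\Phi=\max\{y,\kappa(y-1)\}$, so $\Phi'\geq1$. Regard
\[
\Psi=gu^kx^k=u^k(\kappa x^k-\kappa+1)_+,\qquad x=1+(1-u)/\kappa,
\]
as a function of $u$, equal to zero for $u\geq1+\kappa$. By Bernoulli's inequality, $\Psi\leq(ux^\kappa)^k\leq1$, so $gu^k\leq y\leq\Phi$. Put $a=(1-s)/q$ and $\beta=2/k$. The left side of (c) equals
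\begin{equation}\label{eq:H}
(1+\kappa)\Big(\beta\,\frac{\Psi(a)}{a}+(1-\beta)\,aJ(a)\Big),\qquad\text{where }J(a)=\int_a^\infty\frac{\Psi(u)}{u^3}\,du .
\end{equation}
We show that this is at most $0.994$, by making three reductions.

First, $\Psi$ is nonincreasing for $u\geq1$. Indeed, its derivative is $ku^{k-1}(\kappa x^k-\kappa+1-ux^{k-1})\leq0$ wherever $\Psi>0$ in this range. As $aJ(a)=a^{-1}\int_1^\infty\Psi(av)v^{-3}\,dv$, we may assume that $a\leq1$.

Second, $\log(\kappa x^k-\kappa+1)$ is concave in $k$ and vanishes at $k=0$. So $\Psi^{1/k}$ is nonincreasing in $k$, and hence so is $\Psi\leq1$. We may therefore put $k=10$ in $\Psi$, provided that we treat both $\beta=0$ and $\beta=1/5$.

Third, we reduce to $\kappa\in\{1,2\}$. For $\kappa=1$, we have $\Psi/u^3=u^7(2-u)^{10}\leq(14/17)^7(20/17)^{10}<1.31$, and
\[
J(1)=\int_0^1(1-v^2)^7(1-v)^3\,dv=\frac{20}{17}\prod_{i=1}^7\frac{2i}{2i+1}-\frac{7}{36}<0.18 .
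\]
For $\kappa=2$, we have $2x^{10}-1\leq1.09x^{15}$, so $\Psi/u^4\leq1.09(6/7)^6(15/14)^{15}<1.22$. Using $u\leq x^{-2}$, we also have
\[
J(1)\leq2\int_{2^{-1/10}}^1(2x^{-4}-x^{-14})\,dx<0.084 .
\]
Substituting these bounds into \eqref{eq:H} gives the following polynomials, each of which is at most $0.97$ on $[0,1]$.
\[
\begin{array}{c|cc}
&\beta=0&\beta=1/5\\\hline
\kappa=1&2(1.49a-1.31a^2)&2(1.192a-0.786a^2)\\
\kappa=2&3(0.694a-0.61a^3)&3(0.5552a-0.244a^3)
\end{array}
\]
For fixed $u$, the function $\Psi$ is convex in $\kappa$, since $\kappa(1+(1-u)/\kappa)_+^{10}$ is. If $u\leq1$, then $(1+\kappa)\Psi$ is also convex in $\kappa$, by the binomial expansion. The first of these facts gives
\begin{align*}
(1+\kappa)J(1)&\leq(1+\kappa)\big((2-\kappa)\cdot0.18+(\kappa-1)\cdot0.084\big)\\
&\leq(2-\kappa)\cdot2\cdot0.18+(\kappa-1)\cdot3\cdot0.084+0.024 .
\end{align*}
So for $\kappa\in[1,2]$, the expression \eqref{eq:H} exceeds a convex combination of the two rows of the table by at most $0.024$. It is thus at most $0.994$, which proves (c). \qed

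\end{document}
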